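\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\Pe}{\mathcal P}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mres}{\,\llcorner\,}

\begin{document}
\title[Phase fields and the Helfrich energy]{Lower semicontinuity and phase field approximation of the Helfrich energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard phase field model for the Helfrich energy $\Gamma$-converges at sets with $C^2$ boundary, for arbitrary spontaneous curvature and in every dimension. For zero spontaneous curvature this is the modified conjecture of De Giorgi, proved by R\"oger--Sch\"atzle in $\R^2$ and $\R^3$. It follows that the Helfrich energy is lower semicontinuous along boundaries of bounded area, although it is not lower semicontinuous on varifolds. The proof rests on an analysis of the density of the limit interface. The density is an integer, it is odd exactly on the phase boundary, and the two outermost layers have density one and satisfy opposite curvature inequalities.
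\end{abstract}
\maketitle

\section{Introduction}

The Helfrich energy of a bounded open set $E\subset\R^{n+1}$ with $C^2$ boundary is
\[
\W_{c_0}(E):=\frac14\int_{\partial E}(H_E-c_0)^2\,d\Ha^n .
\]
Here $H_E$ is the sum of the principal curvatures, positive for balls, and $c_0$ is the \emph{spontaneous curvature}. It was proposed as a model for lipid bilayers \cite{Hel}, and it reduces to the Willmore energy if $c_0=0$. Its variational theory has been developed in two settings.

In the \emph{sharp interface} setting one passes to varifold limits. For $c_0=0$ the varifold energy is lower semicontinuous, and Sch\"atzle \cite{Sch09} deduced lower semicontinuity for currents. For $c_0\ne0$ the first step fails, because surfaces of nonzero constant mean curvature can converge to a double plane \cite{GB}. The known positive results therefore restrict the problem. They concern spheres \cite{MS}, minimizing sequences of fixed genus \cite{Eich}, energies with a convexifying Gauss curvature term \cite{BLS}, or energies small enough to force density one \cite{RuS23,RuS24}.

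In the \emph{phase field} setting, $E$ is replaced by a function $u\in C^2(\Omega)$ on an open set $\Omega\subset\R^{n+1}$. With $F(u)=\frac12(1-u^2)^2$ and $\sigma=\int_{-1}^1(1-t^2)\,dt$, put
\begin{align*}
\Pe^\eps(u)&:=\frac1\sigma\int_\Omega\Big(\frac\eps2|\nabla u|^2+\frac1\eps F(u)\Big)dx,\\
\W^\eps_{c_0}(u)&:=\frac1{4\sigma\eps}\int_\Omega\Big(-\eps\Delta u+\frac1\eps F'(u)-c_0(1-u^2)\Big)^2dx .
\end{align*}
For $c_0=0$, the $\Gamma$-convergence of $\Pe^\eps+\W_0^\eps$ at smooth sets is a conjecture of De Giorgi \cite{DG}, in the form given to it by Bellettini--Paolini \cite{BP}. R\"oger--Sch\"atzle \cite{RS06} proved it in $\R^2$ and $\R^3$, see also \cite{Mos,NT}. In higher dimensions, compactness is known under stronger integrability of the diffuse mean curvature \cite{HT,NW}. The model with $c_0\ne0$ is that of Du--Liu--Ryham--Wang \cite{DLRW}. The $\Gamma$-convergence result for Helfrich-type energies in \cite{BM} assumes $c_0=0$. To our knowledge, the lower bound has remained open for $c_0\neq0$, even in $\R^3$, and for $c_0=0$ if $n\ge3$. We prove it in all cases.

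\begin{theorem}\label{thm:gamma}
Let $n\ge1$ and let $c_0\colon\Omega\to\R$ be bounded and continuous. Suppose that $u_\eps\to2\chi_E-1$ in $L^1_{\rm loc}(\Omega)$ and that $\Pe^\eps(u_\eps)+\W^\eps_{c_0}(u_\eps)$ is bounded. Then $\partial^*E$ is $C^2$-rectifiable and
\begin{equation}\label{eq:liminf}
\frac14\int_{\Omega\cap\partial^*E}(H_E-c_0)^2\,d\Ha^n\le\liminf_{\eps\to0}\W^\eps_{c_0}(u_\eps).
\end{equation}
For every $\lambda>0$ and every open $E\Subset\Omega$ with $C^2$ boundary,
\[
\Gamma(L^1_{\rm loc})\text{-}\lim_{\eps\to0}\big(\W^\eps_{c_0}+\lambda\Pe^\eps\big)(2\chi_E-1)=\W_{c_0}(E)+\lambda\Ha^n(\partial E).
\]

The left side of \eqref{eq:liminf} cannot be weighted by the density of the limit interface: for constant $c_0>0$, equality can hold with a flat limit of density three.
\end{theorem}

The last assertion shows that the route taken in \cite{RS06,Sch09}, which first bounds the energy of the limit varifold and then discards the multiplicity, is closed for $c_0\ne0$. Nevertheless, Theorem \ref{thm:gamma} extends Sch\"atzle's lower semicontinuity theorem for boundaries, with no assumption on genus, multiplicity or size of the energy.

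\begin{theorem}\label{thm:lsc}
Let $c_0\colon\R^{n+1}\to\R$ be bounded and continuous. Let $E_j$ be bounded open sets with $C^2$ boundary such that $\Ha^n(\partial E_j)+\W_{c_0}(E_j)$ is bounded and $E_j\to E$ in $L^1_{\rm loc}$. Then $\partial^*E$ is $C^2$-rectifiable and
\[
\frac14\int_{\partial^*E}(H_E-c_0)^2\,d\Ha^n\le\liminf_{j\to\infty}\W_{c_0}(E_j).
\]
\end{theorem}

Both results depend on the following description of the limit interface. For $n\le2$, its first part is the compactness theorem of \cite{RS06}. The notation is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:compact}
Let $n\ge1$. Suppose that $u_\eps\to2\chi_E-1$ in $L^1_{\rm loc}(\Omega)$ and that $\Pe^\eps(u_\eps)+\W^\eps_0(u_\eps)$ is bounded. Along a subsequence, the discrepancy tends to zero in $L^1_{\rm loc}$, the diffuse varifolds converge to a varifold $V$, and the energy measures converge to $\mu=\|V\|$. The varifold $\sigma^{-1}V$ is integral, and its mean curvature satisfies
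\[
\int_U|\vec H|^2\,d\mu\le\liminf_{\eps\to0}\alpha_\eps(U)\qquad\text{for all open }U\subset\Omega .
\]
Its density is odd at $\mu$-almost every point of $\partial^*E$ and even at $\mu$-almost every other point.
\end{theorem}

Our strategy resembles the density analysis of Rupp--Scharrer \cite{RuS24}. They determine the possible densities by blow-up, use the absence of boundary to restrict them, and then apply regularity theory where the density is one. In their setting, the Li--Yau inequality forces density one. We have no energy threshold, so we cut a layer of density one out of the interface instead. Near a typical point of $\partial^*E$ there is an odd number of layers, and the two outermost ones have the orientation of $\partial^*E$. The other layers can only pull them inwards (Lemma \ref{lem:outer}). Hence $H_E$ lies between their mean curvatures, and one of the two pays at least $(H_E-c_0)^2$. Outermost sheets were used by Sch\"atzle \cite{Sch01} and R\"oger--Tonegawa \cite{RT}, through maximum principles that need the curvature to be given by a sufficiently regular ambient function. Our inequality is an integral one and needs no such assumption.

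The obstacle in higher dimensions is a lower density bound. The usual proof by monotonicity needs a rate for the discrepancy. We replace it by a projection argument which only needs convergence in $L^1$ (Lemmas \ref{lem:convex} and \ref{lem:lower}). We do not identify the $\Gamma$-limit at nonsmooth sets, where \eqref{eq:liminf} is only a lower bound.

Section \ref{sec:prelim} fixes notation and collects basic estimates. The density analysis is carried out in Section \ref{sec:density}, and the theorems are proved in Section \ref{sec:proof}. Section \ref{sec:appl} gives two situations in which the density is one. The examples in Section \ref{sec:ex} prove the last assertion of Theorem \ref{thm:gamma}. The main results we quote are stated in the appendix.

\section{Preliminaries}\label{sec:prelim}

The reduced boundary $\partial^*E$ of a set of finite perimeter is \emph{$C^2$-rectifiable} if countably many $C^2$ hypersurfaces cover $\Ha^n$-almost all of it. Their mean curvatures, taken with respect to the outer normal $\nu_E$, then define $H_E$ almost everywhere on $\partial^*E$, independently of the cover.

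Throughout, $\eps$ runs through a sequence tending to zero, and we write $u=u_\eps$. Constants depend only on $n$ unless we say otherwise. The energy density, the discrepancy and the diffuse mean curvature are
\[
e=\frac\eps2|\nabla u|^2+\frac{F(u)}\eps,\qquad
\xi=\frac\eps2|\nabla u|^2-\frac{F(u)}\eps,\qquad
v=-\eps\Delta u+\frac{F'(u)}\eps .
\]
We set $\mu_\eps=e\,dx$ and $\alpha_\eps=\eps^{-1}v^2dx$, and define the diffuse varifold by $V_\eps(\varphi)=\int\varphi(x,(\nabla u)^\perp)\,\eps|\nabla u|^2dx$. The tensor $S=eI-\eps\nabla u\otimes\nabla u$ has divergence $v\nabla u$. Thus, for Lipschitz fields $X$ with compact support,
\begin{equation}\label{eq:stress}
\int S:DX\,dx=\int\Div_TX\,dV_\eps(x,T)-\int\xi\Div X\,dx=-\int v\,X\cdot\nabla u\,dx .
\end{equation}

We often split $x=(y,z)\in\R^n\times\R$ and write $D_r$ for the ball of radius $r$ about $0$ in $\R^n$. From $(a-b)^2\le|a^2-b^2|$ for $a,b\ge0$ we get $0\le e-|1-u^2||u_z|\le|\xi|+\eps|\nabla_yu|^2$. Consequently,
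\begin{equation}\label{eq:four}
e,\quad\eps|\nabla u|^2,\quad\eps u_z^2,\quad|1-u^2||u_z|\qquad\text{differ by at most }2\big(|\xi|+\eps|\nabla_yu|^2\big).
\end{equation}

In this section and in Lemmas \ref{lem:lower}--\ref{lem:integer} we assume the hypotheses of Theorem \ref{thm:compact}. We pass to a subsequence along which $\mu_\eps$, $\alpha_\eps$, $V_\eps$ and $\xi^-dx$ converge to Radon measures $\mu$, $\alpha$, $V$ and $\beta$. By the Modica--Mortola inequality \cite{Mod87}, $\sigma\Ha^n\mres\partial^*E\le\mu$.

The next two lemmas are local versions of estimates of Chen \cite{Chen}, see also \cite{RS06}.

\begin{lemma}\label{lem:tail}
Let $\eta\in C_c^\infty(\Omega)$, $0<\delta\le\frac14$ and $R_\eps=\eps^2\int(\eta^2v^2/\eps+|\nabla\eta|^2e)$. Then
\begin{align}
\int_{\{|u|\ge1-\delta\}}\eta^2\Big(e+\frac{F'(u)^2}\eps\Big)&\le C\delta\int\eta^2e+CR_\eps,\label{eq:tail}\\
\int\eta^2\Big(\eps^3|D^2u|^2+\frac{F'(u)^2}\eps\Big)&\le C\int\eta^2e+CR_\eps.\label{eq:H2}
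\end{align}
\end{lemma}

\begin{proof}
Let $g(t)=F'(t)$ for $|t|\ge1-\delta$ and $g(t)=-2\delta(2-\delta)t$ otherwise. Then $g$ is continuous and $g^2\le gF'$. For $|t|>1-\delta$ we have $g'\ge1$ and $F\le F'^2$, and for $|t|<1-\delta$ we have $g'\ge-4\delta$. Multiplying the definition of $v$ by $\eta^2g(u)$ gives
\[
\int\eta^2\Big(\eps g'|\nabla u|^2+\frac{gF'}\eps\Big)=\int\eta^2gv-2\eps\int\eta g\,\nabla\eta\cdot\nabla u\le\int\frac{\eta^2g^2}{2\eps}+CR_\eps .
\]
This proves \eqref{eq:tail}. Since $F'^2\le8F$ on $[-1,1]$, it also bounds the second term in \eqref{eq:H2}. For the first term, use $\int\eta^2|D^2u|^2\le2\int\eta^2(\Delta u)^2+C\int|\nabla\eta|^2|\nabla u|^2$ and $\eps\Delta u=F'(u)/\eps-v$.
\end{proof}

\begin{lemma}\label{lem:xiplus}
We have $\xi^+\to0$ in $L^1_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
We first work with $\eps=1$. Testing the equation with $\eta^4u$ and absorbing lower order terms into $\int\eta^4u^4$ gives
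\begin{equation}\label{eq:apriori}
\int_{B_1}e\le C+C\int_{B_2}v^2 .
\end{equation}
We claim that for each $\tau\in(0,1)$ there are $R\ge2$ and $\kappa>0$ such that $\int_{B_R}v^2\le\kappa$ implies $\int_{B_1}\xi^+\le\tau^2$. Otherwise, take counterexamples with $R\to\infty$ and $\kappa\to0$. By \eqref{eq:apriori} and \eqref{eq:H2}, they are bounded in $W^{2,2}_{\rm loc}\cap L^6_{\rm loc}$. A subsequence converges in $W^{1,2}_{\rm loc}\cap L^4_{\rm loc}$ to an entire solution of $\Delta u=F'(u)$ whose energy on unit balls is uniformly bounded. By Kato's inequality, $w=(|u|-1)^+$ satisfies $\Delta w\ge4w$. Testing with $\exp(-s\sqrt{1+|x|^2})$ for small $s>0$ gives $w=0$. So $\xi\le0$ by Theorem \ref{thm:modica}, a contradiction.

Fix $\delta\in(0,\frac14]$, and $p>2$ such that $W^{1,2}(B_1)\subset L^p(B_1)$. Put $A=B_1\cap\{|u|<1-\delta\}$. There are three cases.
\begin{itemize}
\item If $\int_{B_R}v^2>\kappa$, then $\int_A\xi^+\le C(\kappa)\int_{B_R}v^2$ by \eqref{eq:apriori}.
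\item If $\int_{B_R}v^2\le\kappa$ and $\int_{B_2}e\ge\tau$, then $\int_A\xi^+\le\tau\int_{B_2}e$ by the claim.
\item If $\int_{B_2}e<\tau$, then $|A|\le C\tau/\delta^2$. H\"older's inequality and \eqref{eq:H2} give $\int_A\xi^+\le C(\tau/\delta^2)^{1-2/p}\int_{B_2}(e+v^2)$.
\end{itemize}
Now cover a compact set $K\subset\Omega$ by balls of radius $\eps$ centered on a lattice of mesh comparable to $\eps$. Rescale each ball and add the estimates. The terms with $v^2$ add up to at most $C(\kappa,R,\delta)\eps^2\alpha_\eps(\Omega)$. Together with \eqref{eq:tail}, this gives
\[
\limsup_{\eps\to0}\int_K\xi^+\le C\big(\delta+\tau+(\tau/\delta^2)^{1-2/p}\big)\sup_\eps\mu_\eps(\Omega).
\]
Let $\tau\to0$ and then $\delta\to0$.
\end{proof}

\section{Density analysis}\label{sec:density}

We first bound the density of $\mu$ from below. The argument follows Almgren's projection method for the Michael--Simon inequality, see \cite{DPP}, with test fields taken from optimal transport. To control the error $\xi^+$, these fields must be both monotone and Lipschitz. We arrange this by the regularization of Lasry--Lions \cite{LL}.

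\begin{lemma}\label{lem:convex}
For every bounded open $Z\subset\R^n$ there is $\phi\in C^{1,1}(\R^n)$ with
\[
0\le D^2\phi\le I,\qquad|\nabla\phi|\le C|Z|^{1/n},\qquad\Delta\phi\ge1\ \text{ a.e.\ in }Z .
\]
\end{lemma}

\begin{proof}
Let $\phi_0$ be the convex function from Theorem \ref{thm:brenier}. Its Lipschitz constant is $L\le C|Z|^{1/n}$, and $\Delta\phi_0\ge n$ a.e.\ in $Z$ by the arithmetic-geometric mean inequality. Define
\[
\psi(a)=\sup_x\Big(\phi_0(a+x)-\tfrac12|x|^2\Big),\qquad\phi(y)=\inf_a\Big(\psi(a)+\tfrac12|y-a|^2\Big).
\]
The function $\psi$ is convex and $L$-Lipschitz. Hence so is its Moreau envelope $\phi$, and $D^2\phi\le I$. By construction, $\phi$ is the infimum of all paraboloids with Hessian $I$ that lie above $\phi_0$. In other words, $\frac12|y|^2-\phi$ is the convex envelope of the superlinear function $\frac12|y|^2-\phi_0$.

Let $y\in Z$ be a point where $\phi$ and $\phi_0$ are twice differentiable and $\Delta\phi_0\ge n$. If $\phi(y)=\phi_0(y)$, then $D^2\phi(y)\ge D^2\phi_0(y)$. If $\phi(y)>\phi_0(y)$, the envelope is affine on an open segment through $y$, so $D^2\phi(y)$ has the eigenvalue $1$. In both cases $\Delta\phi(y)\ge1$.
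\end{proof}

\begin{lemma}\label{lem:lower}
There is $c>0$ such that $\liminf_{r\to0}r^{-n}\mu(B_r(x))\ge c$ for $\mu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
Fix $\delta=\delta(n)$ such that $C\delta\le\frac12$ in \eqref{eq:tail}. Let $Q\Subset\Omega$ be an open coordinate cube of side $4r$ centered at $x$. Choose $0\le\eta\le1$ in $C_c^\infty(Q)$ with $\eta=1$ on $B_r(x)$ and $|\nabla\eta|\le C/r$.

Let $z$ be any one of the coordinates, and let $Z\subset\R^n$ be the projection of $Q\cap\{|u|<1-\delta\}$ along the $z$-axis. Consider the segment of $Q$ above some $y\in Z$. Either $|u|\le1-\delta/2$ on all of it, or $|u|$ passes from $1-\delta$ to $1-\delta/2$. Since $e\ge F(u)/\eps$ and $e\ge|1-u^2||u_z|$, we get $\int e\,dz\ge c$ in both cases, provided $\eps\le r$. Therefore $|Z|\le C\mu_\eps(Q)$.

Take $\phi$ from Lemma \ref{lem:convex} and use $X=\eta^2(\nabla\phi(y),0)$ in \eqref{eq:stress}. The block of $S$ in the $y$-variables is at least $(\eps u_z^2-\xi)I$. Its contraction with $D^2\phi$ is thus at least $(\eps u_z^2+\xi^-)\Delta\phi-n\xi^+$. Using $|S|\le Ce$, we obtain
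\[
\int_{\{|u|<1-\delta\}}\eta^2(\eps u_z^2+\xi^-)\le C\mu_\eps(Q)^{1/n}\Big(\sqrt{\alpha_\eps(Q)\mu_\eps(Q)}+\frac{\mu_\eps(Q)}r\Big)+n\int_Q\xi^+ .
\]
Sum over the $n+1$ choices of $z$, use $e\le\eps|\nabla u|^2+\xi^-$, and add \eqref{eq:tail}. By Lemma \ref{lem:xiplus}, we get in the limit, with $K=3\sqrt{n+1}$ and balls centered at $x$,
\[
\mu(B_r)\le C\mu(B_{Kr})^{1/n}\Big(\sqrt{\alpha(B_{Kr})\mu(B_{Kr})}+\frac{\mu(B_{Kr})}r\Big).
\]

By the differentiation theorem for Radon measures, both $\alpha(B_r)/\mu(B_r)$ and $r^{n+1}/\mu(B_r)$ stay bounded as $r\to0$, for $\mu$-a.e.\ $x$. At such a point, $\vartheta(r)=r^{-n}\mu(B_r)$ satisfies $\vartheta(r)\le C_1\vartheta(Kr)^{1+1/n}$ for small $r$, with $C_1=C_1(n)$. If $C_1\vartheta(r_0)^{1/n}\le K^{-2}$ for one small $r_0$, iteration gives $\vartheta(K^{-k}r_0)\le K^{-2k}\vartheta(r_0)$ for all $k$. This contradicts the boundedness of $r/\vartheta(r)$.
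\end{proof}

With the lower bound at hand, Ilmanen's argument \cite{Ilm} removes the negative part of the discrepancy.

\begin{lemma}\label{lem:rect}
We have $\xi\to0$ in $L^1_{\rm loc}$ and $\mu=\|V\|$. The varifold $V$ is rectifiable, and its mean curvature satisfies the estimate in Theorem \ref{thm:compact}.
\end{lemma}

\begin{proof}
Lemma \ref{lem:xiplus} and $e=\eps|\nabla u|^2-\xi$ give $\mu=\|V\|+\beta$. For $X\in C^1_c(U)$, the right side of \eqref{eq:stress} is at most $\alpha_\eps(U)^{1/2}\|X\|_{L^2(\|V_\eps\|)}$ in modulus. So there is $\vec H\in L^2(\mu)$ which satisfies the asserted estimate and
\[
\int\Div_TX\,dV+\int\Div X\,d\beta=-\int X\cdot\vec H\,d\mu .
\]
Consider a point, taken as the origin, at which Lemma \ref{lem:lower} holds and $\int_{B_r}|\vec H|\,d\mu\le C_0\mu(B_r)$ for some $C_0$ and all small $r$. This includes $\mu$-almost all points. Let $\varphi$ be smooth and nonincreasing, with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. Put $I(r)=\int\varphi(|x|/r)\,d\mu$. The field $X=\varphi(|x|/r)x$ yields
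\[
nI-rI'+\beta(B_{r/2})\le C_0rI,\qquad\text{hence}\qquad\big(\exp(C_0r)\,r^{-n}I\big)'\ge r^{-n-1}\beta(B_{r/2}).
\]
Thus $r^{-n-1}\beta(B_r)$ is integrable near $0$, and $\liminf r^{-n}\beta(B_r)=0$. By Lemma \ref{lem:lower}, $d\beta/d\mu=0$ almost everywhere. Since $\beta\le\mu$, we conclude that $\beta=0$. Rectifiability now follows from Theorem \ref{thm:allard}.
\end{proof}

Next we determine the possible densities. For bounded diffuse mean curvature, quantization and parity go back to Hutchinson--Tonegawa \cite{HT}. We reduce the question to a single line by means of Allard's strong constancy argument \cite{All86}.

\begin{lemma}\label{lem:integer}
At $\mu$-a.e.\ point, the density of $\mu$ is $N\sigma$ with $N\in\mathbb N$, and $N$ is odd if and only if the point belongs to $\partial^*E$.
\end{lemma}

\begin{proof}
For $\mu$-a.e.\ $x_0$, the varifold $V$ has a tangent plane, say $\{z=0\}$, with density $\Theta>0$, and $\alpha(B_r(x_0))=O(r^n)$. Moreover, the blow-up of $2\chi_E-1$ is a function $u_\infty$ with values $\pm1$ which is constant on each side of this plane, and which jumps if and only if $x_0\in\partial^*E$. Rescaling by $1/r$ replaces $\eps$ by $\eps/r$ and multiplies $\mu_\eps$ and $\alpha_\eps$ by $r^{-n}$ and $r^{2-n}$. A diagonal sequence, again denoted by $u$, therefore satisfies on $(-3,3)^{n+1}$
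\[
\eps\to0,\quad\mu_\eps\to\Theta\Ha^n\mres\{z=0\},\quad\int\Big(\eps|\nabla_yu|^2+|\xi|+\frac{v^2}\eps+|u-u_\infty|\Big)\to0 .
\]
Choose $0\le\chi\le1$ in $C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and put $m(y)=\int\chi e\,dz$. Using fields $\chi(z)(Y(y),0)$ in \eqref{eq:stress}, we find $\nabla m=\Div A+f$, where
\[
A=\int\chi\,\eps\nabla_yu\otimes\nabla_yu\,dz,\qquad f=\int(\chi v-\eps\chi'u_z)\nabla_yu\,dz
\]
tend to zero in $L^1$. For $\eta\in C_c^\infty(D_2)$ it follows that
\[
\eta m=\Delta^{-1}\Div\Div(\eta A)+\Delta^{-1}\Div\big(\eta f-A\nabla\eta+m\nabla\eta\big).
\]
The first term tends to zero in distributions, and also in measure by the weak $L^1$ estimate of Calder\'on--Zygmund. The second is the convolution of a locally integrable kernel with a bounded sequence in $L^1$ supported in $D_2$, so it is precompact in $L^1_{\rm loc}$. Since $m\to\Theta$ in distributions, $m\to\Theta$ in measure on $D_1$.

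Fix $\delta\in(0,\frac14]$. By Lemma \ref{lem:tail} and Chebyshev's inequality, we can choose $y=y_\eps\in D_1$ such that $m(y)\to\Theta$ and, on the segment $\{y\}\times(-2,2)$,
\begin{gather*}
\int\eps^3u_{zz}^2\,dz\le C,\qquad\int_{\{|u|\ge1-\delta\}}e\,dz\le C\delta,\\
\int\big(\eps|\nabla_yu|^2+|\xi|\big)dz+\int_{\{|z|>1/2\}}\big(e+|u-u_\infty|\big)dz\to0 .
\end{gather*}
Here $C$ depends on $\Theta$ but not on $\delta$. The last integral shows that $u(y,\pm1)\to u_\infty(y,\pm1)$.

Suppose that $u_z=0$ and $|u|\le1-\delta$ at some $z_0\in[-1,1]$. The first bound gives $\eps|u_z|\le C(|z-z_0|/\eps)^{1/2}$. Then $F(u)/\eps-\eps u_z^2/2\ge c/\eps$ on an interval of length $c\eps$, where $c>0$ is independent of $\eps$. For small $\eps$ this contradicts $\int(\eps|\nabla_yu|^2+|\xi|)\,dz\to0$.

Hence $\{z\in[-1,1]:|u|<1-\delta\}$ consists of $N$ intervals, on each of which $u$ moves monotonically between $-1+\delta$ and $1-\delta$. The number $N$ is odd exactly if $u_\infty$ jumps. By \eqref{eq:four},
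\[
\Big|\Theta-N\int_{-1+\delta}^{1-\delta}(1-t^2)\,dt\Big|\le C\delta+o(1).
\]
Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

The last lemma of this section isolates the layer that is visible from above. It holds for every $\eps>0$ and uses no energy bound.

\begin{lemma}\label{lem:outer}
Let $u\in C^2(\overline{D_r}\times[a,b])$, and set
\[
\tilde u(y,z)=\max_{z\le s\le b}u(y,s),\qquad G=\{\tilde u=u\}.
\]
Then $u_z\le0$ a.e.\ on $G$, and for a.e.\ $y$
\begin{equation}\label{eq:one}
k(y):=\int_a^b\chi_G\,|1-u^2||u_z|\,dz=\int_{u(y,b)}^{\tilde u(y,a)}|1-t^2|\,dt .
\end{equation}
For every $0\le\phi\in C_c^1(D_r)$,
\begin{equation}\label{eq:outer}
\int_G\phi\,v\,|u_z|\,dx\ge\int_G\eps|u_z|\,\nabla_yu\cdot\nabla\phi\,dx-\int_{D_r}\phi\,\big(e(y,a)+e(y,b)\big)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
We have $\tilde u(y,z)=\max_{0\le t\le1}u(y,z+t(b-z))$, so $\tilde u$ is Lipschitz and semiconvex. It is nonincreasing in $z$, and locally independent of $z$ outside $G$. On $G$ the function $\tilde u-u\ge0$ attains its minimum, so $\nabla\tilde u=\nabla u$ and $D^2\tilde u\ge D^2u$ a.e.\ there. Thus $-\tilde u_z=|u_z|\chi_G$ a.e., which proves the first two assertions.

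The singular part of the Hessian of a semiconvex function is nonnegative. Hence $\Delta\tilde u\ge f$ in distributions, where $f$ is bounded and equals $\Delta u$ on $G$. Let $\Psi\ge0$ be Lipschitz with compact support in the open cylinder, and denote mollification by an index $\kappa$. Multiply $\Delta\tilde u_\kappa\ge f_\kappa$ by $-\Psi\,\partial_z\tilde u_\kappa\ge0$ and integrate by parts. As $\kappa\to0$, the gradients converge in $L^2_{\rm loc}$, and we obtain
\[
\int\Big(\tilde u_z\nabla\tilde u\cdot\nabla\Psi-\tfrac12|\nabla\tilde u|^2\Psi_z\Big)\ge\int_G\Psi\,|u_z|\,\Delta u .
\]
Insert $\eps\Delta u=F'(u)/\eps-v$ and use $\int_G\Psi|u_z|F'(u)=\int F(\tilde u)\Psi_z$. Writing $\tilde e$ for the energy density of $\tilde u$, we arrive at
\[
\int_G\Psi\,v\,|u_z|\ge\int_G\eps|u_z|\,\nabla_yu\cdot\nabla_y\Psi+\int(\tilde e-\eps\tilde u_z^2)\,\Psi_z .
\]
Take $\Psi=\phi(y)\chi(z)$, where $\chi$ rises from $0$ to $1$ near $a$ and falls back to $0$ near $b$. Near $a$ we use $\tilde e-\eps\tilde u_z^2\ge-\eps u_z^2/2\ge-e$. Near $b$ we use $\tilde e(y,z)\le\max_{z\le s\le b}e(y,s)$, which holds wherever $\tilde u$ is differentiable, by the first formula of the proof. Letting $\chi\uparrow\chi_{(a,b)}$ gives \eqref{eq:outer}.
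\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Combine Lemmas \ref{lem:rect} and \ref{lem:integer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Pass to a subsequence which realizes the lower limit. Since $c_0$ is bounded and $(1-u^2)^2/\eps\le2e$, Theorem \ref{thm:compact} applies. By Theorem \ref{thm:menne} and $\sigma\Ha^n\mres\partial^*E\le\mu$, the set $\partial^*E$ is $C^2$-rectifiable.

Put $w=v-c_0(1-u^2)$. We may assume that $\eps^{-1}w^2dx$ converges to a Radon measure $\gamma$. Let $g$ be the derivative of $\gamma$ with respect to $\Ha^n\mres\partial^*E$. For \eqref{eq:liminf}, it suffices to prove
\begin{equation}\label{eq:goal}
g\ge\sigma(H_E-c_0)^2\qquad\Ha^n\text{-a.e.\ on }\partial^*E .
\end{equation}
Replacing $(u,E,c_0)$ by $(-u,\Omega\setminus E,-c_0)$ preserves $\gamma$ and reverses the sign of $H_E-c_0$. So we only need to consider points where $H_E>c_0$.

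\emph{Step 1: choice of the point.} Almost every point of $\partial^*E$ has the following properties, in coordinates in which it is the origin and $\nu_E=e_{n+1}$. We write $C_r=\overline{D_r}\times[-r,r]$.
\begin{itemize}
\item The rescaled measures $r^{-n}\gamma(r\,\cdot)$ converge to $g(0)\Ha^n\mres\{z=0\}$, and $\mu(C_r)=O(r^n)$.
\item There is a $C^2$ graph $M=\{z=h(y)\}$ with $h(0)=0$ and $\nabla h(0)=0$ such that $\mu(C_r\setminus M)=o(r^n)$. The matrix $A=D^2h(0)$ satisfies $H_E(0)=-\operatorname{tr}A$.
\item The tangent plane $T_0V$ is $\{z=0\}$, and by Theorem \ref{thm:menne},
\begin{equation}\label{eq:decay}
\mu\big(C_r\cap\{|z|\ge r/2\}\big)+\int_{C_r}|T_xV-T_0V|^2\,d\mu=O(r^{n+2}).
\end{equation}
\end{itemize}
For quantities depending on $\eps$ and $r$, we write $X\approx Y$ if $\limsup_{\eps\to0}|X-Y|=o(r^n)$ as $r\to0$. Varifold convergence, \eqref{eq:decay} and Lemma \ref{lem:rect} give
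\begin{equation}\label{eq:small}
\int_{C_r}\big(\eps|\nabla_yu|^2+|\xi|\big)\approx0 .
\end{equation}
The blow-up of $E$ is $\{z<0\}$. By Fubini's theorem and \eqref{eq:decay}, we can thus choose $a\in(-r,-r/2)$ and $b\in(r/2,r)$, depending on $\eps$ and $r$, with
\begin{equation}\label{eq:slices}
\int_{D_r}\big(e(y,a)+e(y,b)+|u(y,a)-1|+|u(y,b)+1|\big)\,dy\approx0 .
\end{equation}
Let $G$ and $k$ be given by Lemma \ref{lem:outer} on $\overline{D_r}\times[a,b]$.

\emph{Step 2: the visible layer has density one.} Since $\tilde u(y,a)\ge u(y,a)$, formula \eqref{eq:one} implies
\[
-|u(y,a)-1|-|u(y,b)+1|\le k(y)-\sigma\le\int_a^b\chi_{\{|u|>1\}}\,e\,dz .
\]
As $\delta$ is arbitrary in \eqref{eq:tail}, we have $\mu_\eps(C_r\cap\{|u|>1\})\to0$. So $\int_{D_r}|k-\sigma|\approx0$ by \eqref{eq:slices}. Together with \eqref{eq:four} and \eqref{eq:small}, this shows that
\begin{equation}\label{eq:unit}
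\int_G\psi\,\eps|\nabla u|^2\approx\int_G\psi\,\eps u_z^2\approx\int_G\psi\,(1-u^2)|u_z|\approx\sigma\int_{D_r}\psi\,dy
\end{equation}
for all functions $\psi=\psi_r(y)$ which are bounded uniformly in $r$.

\emph{Step 3: the flux through the layer.} For a hyperplane $T$, let $p(T)\in\R^n$ be the $y$-component of the orthogonal projection of $e_{n+1}$ onto $T$. Since $u_z\le0$ a.e.\ on $G$,
\[
\eps|u_z|\nabla_yu=\eps|\nabla u|^2\,p\big((\nabla u)^\perp\big)\qquad\text{a.e.\ on }G .
\]
At $\mu$-a.e.\ point of $M\cap C_r$ we have $p(T_xV)=\nabla h/(1+|\nabla h|^2)=Ay+o(r)$. Outside $M$ we use $|p(T_xV)|\le|T_xV-T_0V|$, the Cauchy--Schwarz inequality, \eqref{eq:decay} and $\mu(C_r\setminus M)=o(r^n)$. Altogether,
\[
\limsup_{\eps\to0}\int_{C_r}|p(T)-Ay|\,dV_\eps\le\int_{C_r}|p(T_xV)-Ay|\,d\mu=o(r^{n+1}).
\]
Fix $0\le\phi\in C_c^1(D_1)$ with $\int\phi=1$, and let $\phi_r(y)=\phi(y/r)$. Then $|\nabla\phi_r|=O(1/r)$, and \eqref{eq:unit} gives
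\begin{equation}\label{eq:flux}
\int_G\eps|u_z|\nabla_yu\cdot\nabla\phi_r\approx\int_G\eps|\nabla u|^2\,Ay\cdot\nabla\phi_r\approx\sigma\int_{D_r}Ay\cdot\nabla\phi_r\,dy=\sigma H_E(0)\,r^n .
\end{equation}

\emph{Step 4: the lower bound.} Continuity of $c_0$ and \eqref{eq:unit} give $\int_G\phi_r\,c_0(1-u^2)|u_z|\approx\sigma c_0(0)r^n$. Subtract this from \eqref{eq:outer}, and use \eqref{eq:slices} and \eqref{eq:flux}. We obtain
\begin{align*}
\sigma\big(H_E(0)-c_0(0)\big)r^n&\le\limsup_{\eps\to0}\int_G\phi_r\,w\,|u_z|+o(r^n)\\
&\le\limsup_{\eps\to0}\Big(\int_{C_r}\phi_r\frac{w^2}\eps\Big)^{1/2}\Big(\int_G\phi_r\,\eps u_z^2\Big)^{1/2}+o(r^n)\\
&\le\sqrt{\sigma g(0)}\;r^n+o(r^n).
\end{align*}
The left side is positive, so \eqref{eq:goal} follows. This proves \eqref{eq:liminf}. Together with $\sigma\Ha^n\mres\partial^*E\le\mu$, it proves the lower bound for the $\Gamma$-limit.

\emph{Step 5: the upper bound.} We use the standard construction \cite{BP}. Let $E\Subset\Omega$ have $C^2$ boundary, and let $d$ be the signed distance to $\partial E$, positive inside. Choose $t_0>0$ such that $\{|d|\le3t_0\}\subset\Omega$ and $d$ is $C^2$ on this set. Let $\zeta\in C_c^\infty(-2t_0,2t_0)$ equal $1$ on $[-t_0,t_0]$, and set
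\[
u_\eps=\zeta(d)\tanh(d/\eps)+(1-\zeta(d))\operatorname{sign}d .
\]
On $\{|d|<t_0\}$ we have $e=(1-u^2)^2/\eps$ and $v=-(1-u^2)\Delta d$. The rest of $\Omega$ contributes exponentially small terms. Since $-\Delta d=H_E$ on $\partial E$, the coarea formula gives $\Pe^\eps(u_\eps)\to\Ha^n(\partial E)$ and $\W^\eps_{c_0}(u_\eps)\to\W_{c_0}(E)$. Also $u_\eps-(2\chi_E-1)\to0$ in $L^1$.

The last assertion of the theorem is proved in Section \ref{sec:triple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsc}]
Take $\Omega=\R^{n+1}$. By Step 5, there are $\eps_j\le1/j$ and $u_j\in C^2(\R^{n+1})$ with
\[
\|u_j-(2\chi_{E_j}-1)\|_{L^1}+|\Pe^{\eps_j}(u_j)-\Ha^n(\partial E_j)|+|\W^{\eps_j}_{c_0}(u_j)-\W_{c_0}(E_j)|\le1/j .
\]
Apply Theorem \ref{thm:gamma} to this sequence.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Prescribed mean curvature}
The following result is of the type proved in \cite{Sch01,RT}. Here the curvature condition is only required up to an error that is small in $L^2$.

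\begin{cor}
In the situation of Theorem \ref{thm:gamma}, suppose that $\W^\eps_{c_0}(u_\eps)\to0$. Then $H_E=c_0$ a.e.\ on $\partial^*E$. Every limit varifold $\sigma^{-1}V$ has density one a.e.\ on $\partial^*E\cap\{c_0\ne0\}$.
\end{cor}

\begin{proof}
The first statement follows from \eqref{eq:liminf}. Write $v\nabla u=w\nabla u+c_0\nabla(u-u^3/3)$. The first term tends to zero in $L^1$, and the second converges to $\sigma c_0D\chi_E$ as a measure. Let $\theta$ be the density of $\sigma^{-1}V$. Then \eqref{eq:stress} gives $\theta\vec H=-c_0\nu_E$ a.e.\ on $\partial^*E$. On the other hand, $\vec H=-H_E\nu_E=-c_0\nu_E$ there, by Theorem \ref{thm:menne}.
\end{proof}

\subsection{Phase fields below the Li--Yau threshold}
For small energy there are no additional layers, and the regularity theorem of \cite{RuS24} applies to the limit.

\begin{cor}
In the situation of Theorem \ref{thm:gamma}, let $\Omega=\R^3$ and suppose that
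\[
\limsup_{\eps\to0}\Big(\sqrt{\W^\eps_{c_0}(u_\eps)}+\tfrac12\|c_0\|_\infty\sqrt{\Pe^\eps(u_\eps)}\Big)<\sqrt{8\pi}.
\]
Then $\mu_\eps\to\sigma\Ha^2\mres\partial^*E$. If $\Ha^2\mres\partial^*E$ is not zero, it is induced by a conformal $W^{2,2}$ Lipschitz embedding of a closed connected orientable surface.
\end{cor}

\begin{proof}
We have $(1-u^2)^2/\eps=e-\xi$ and $\xi\to0$ in $L^1_{\rm loc}$. The triangle inequality and Theorem \ref{thm:compact} therefore show that each limit $\sigma^{-1}V$ has Willmore energy below $8\pi$. By Theorem \ref{thm:rs}, its density is less than two, and hence equal to one almost everywhere. The parity statement of Theorem \ref{thm:compact} shows that it is the varifold of $\partial^*E$, which is induced by a current without boundary. Apply the second part of Theorem \ref{thm:rs}.
\end{proof}

\section{Examples}\label{sec:ex}

In this section $\Omega=(-1,1)^{n+1}$, and $c_0>0$ is constant.

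\subsection{A double layer with zero energy}
The following is a diffuse counterpart of the example in \cite{GB}. Consider the equation
\[
\eps^2q'^2=(1+q)^2\Big((1-q)^2-\tfrac23\eps c_0(2-q)\Big).
\]
For small $\eps$, the last factor has a simple zero $q_0\in(0,1)$, and $1-q_0$ is comparable to $\sqrt\eps$. Let $q$ be the nonconstant even solution with $q(0)=q_0$. It decreases to $0$ within a distance $O(\eps|\log\eps|)$. After that $\eps|q'|\ge(1+q)/2$, so $q$ tends to $-1$ exponentially. Differentiating the equation gives $\eps^2q''=F'(q)-\eps c_0(1-q^2)$. Hence $u=q(z)$ satisfies $\W^\eps_{c_0}(u)=0$.

Furthermore, $\int\eps q'^2dz=2\int_{-1}^{q_0}\eps|q'|\,dq\to2\sigma$, and $\xi=-\frac{c_0}3(1+q)^2(2-q)$ tends to zero in $L^1$. So $E$ is empty and $\mu=2\sigma\Ha^n\mres\{z=0\}$. The limit is a double plane with positive Helfrich energy, although $\W^\eps_{c_0}$ vanishes along the sequence.

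\subsection{A flat interface of density three}\label{sec:triple}
Let $u=-\tanh(z/\eps)$ for $z\le\sqrt\eps$ and $u=q(z-3\sqrt\eps)$ for $z\ge2\sqrt\eps$. In between, both functions differ from $-1$ by $O(\exp(-c/\sqrt\eps))$ in $C^2$, and we interpolate with a cutoff function. Then $E=\Omega\cap\{z<0\}$ and $\mu=3\sigma\Ha^n\mres\{z=0\}$. In the limit only the first layer contributes to $\W^\eps_{c_0}$, and it has $v=0$. Thus
\[
\W^\eps_{c_0}(u)\to\tfrac14c_0^2\,\Ha^n(\Omega\cap\partial E),
\]
which is equality in \eqref{eq:liminf}. The energy weighted by the density is three times as large.

\appendix
\section{}

We state the results quoted above.

\begin{theorem}[Modica \cite{Mod85}]\label{thm:modica}
Every bounded entire solution of $\Delta u=F'(u)$ satisfies $\frac12|\nabla u|^2\le F(u)$.
\end{theorem}

\begin{theorem}[Brenier \cite{Bre}, McCann \cite{McC}]\label{thm:brenier}
Let $Z\subset\R^n$ be bounded and open, and let $|D_L|=|Z|$. There is a convex $L$-Lipschitz function $\phi_0$ on $\R^n$ whose pointwise Hessian satisfies $\det D^2\phi_0=1$ a.e.\ in $Z$.
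\end{theorem}

\begin{theorem}[{Allard \cite[5.5(1)]{All72}}]\label{thm:allard}
An $n$-varifold $V$ with locally bounded first variation and positive upper $n$-density $\|V\|$-a.e.\ is rectifiable.
\end{theorem}

\begin{theorem}[{Menne \cite[Theorem 4.8]{Men}, Sch\"atzle \cite[Theorem 3.1]{Sch09}}]\label{thm:menne}
Let $V$ be an integral $n$-varifold whose first variation is given by a mean curvature $\vec H\in L^2_{\rm loc}(\|V\|)$. Then $\|V\|$ is concentrated on countably many $C^2$ submanifolds of dimension $n$. Almost everywhere on each of them, its tangent plane and mean curvature vector agree with those of $V$. For $\|V\|$-a.e.\ $x_0$, as $r\to0$,
\[
\int_{B_r(x_0)}\Big(\frac{\operatorname{dist}(x-x_0,T_{x_0}V)^2}{r^2}+|T_xV-T_{x_0}V|^2\Big)\,d\|V\|=O(r^{n+2}).
\]
\end{theorem}

\begin{theorem}[{Rupp--Scharrer \cite[Theorems 1.2, 1.3 and Appendix A]{RuS24}}]\label{thm:rs}
Let $V\ne0$ be an integral $2$-varifold in $\R^3$ with finite mass and $\frac14\int|\vec H|^2d\|V\|<8\pi$. Then its density is less than two everywhere. If $V$ is induced by an integral current without boundary, then it is induced by a conformal $W^{2,2}$ Lipschitz embedding of a closed connected orientable surface.
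\end{theorem}

\begin{thebibliography}{99}
\bibitem{All72} W.~K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{All86} W.~K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. 44 (1986).
\bibitem{BM} G. Bellettini, L. Mugnai, Approximation of Helfrich's functional via diffuse interfaces, SIAM J. Math. Anal. 42 (2010).
\bibitem{BP} G. Bellettini, M. Paolini, Approssimazione variazionale di funzionali con curvatura, Seminario di Analisi Matematica, Univ. Bologna (1993).
\bibitem{BLS} K. Brazda, L. Lussardi, U. Stefanelli, Existence of varifold minimizers for the multiphase Canham--Helfrich functional, Calc. Var. PDE 59 (2020).
\bibitem{Bre} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991).
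\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, J. Differential Geom. 44 (1996).
\bibitem{DG} E. De Giorgi, Some remarks on $\Gamma$-convergence and least squares method, in: Composite media and homogenization theory, Birkh\"auser, 1991.
\bibitem{DPP} G. De Philippis, A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, preprint (2024).
\bibitem{DLRW} Q. Du, C. Liu, R. Ryham, X. Wang, Modeling the spontaneous curvature effects in static cell membrane deformations by a phase field formulation, Commun. Pure Appl. Anal. 4 (2005).
\bibitem{Eich} S. Eichmann, Lower semicontinuity for the Helfrich problem, Ann. Global Anal. Geom. 58 (2020).
\bibitem{GB} K. Gro{\ss}e-Brauckmann, New surfaces of constant mean curvature, Math. Z. 214 (1993).
\bibitem{Hel} W. Helfrich, Elastic properties of lipid bilayers: theory and possible experiments, Z. Naturforsch. C 28 (1973).
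\bibitem{HT} J.~E. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, Calc. Var. PDE 10 (2000).
\bibitem{Ilm} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature, J. Differential Geom. 38 (1993).
\bibitem{LL} J.-M. Lasry, P.-L. Lions, A remark on regularization in Hilbert spaces, Israel J. Math. 55 (1986).
\bibitem{McC} R.~J. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).
\bibitem{Men} U. Menne, Second order rectifiability of integral varifolds of locally bounded first variation, J. Geom. Anal. 23 (2013).
\bibitem{Mod85} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Mod87} L. Modica, The gradient theory of phase transitions and the minimal interface criterion, Arch. Ration. Mech. Anal. 98 (1987).
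\bibitem{MS} A. Mondino, C. Scharrer, Existence and regularity of spheres minimising the Canham--Helfrich energy, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{Mos} R. Moser, A higher order asymptotic problem related to phase transitions, SIAM J. Math. Anal. 37 (2005).
\bibitem{NT} Y. Nagase, Y. Tonegawa, A singular perturbation problem with integral curvature bound, Hiroshima Math. J. 37 (2007).
\bibitem{NW} H.~T. Nguyen, S. Wang, Quantization of the energy for the inhomogeneous Allen--Cahn mean curvature, Math. Ann. (2024).
\bibitem{RS06} M. R\"oger, R. Sch\"atzle, On a modified conjecture of De Giorgi, Math. Z. 254 (2006).
\bibitem{RT} M. R\"oger, Y. Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, Calc. Var. PDE 32 (2008).
\bibitem{RuS23} F. Rupp, C. Scharrer, Li--Yau inequalities for the Helfrich functional and applications, Calc. Var. PDE 62 (2023).
\bibitem{RuS24} F. Rupp, C. Scharrer, Global regularity of integral 2-varifolds with square integrable mean curvature, arXiv:2404.12136.
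\bibitem{Sch01} R. Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, J. Differential Geom. 58 (2001).
\bibitem{Sch09} R. Sch\"atzle, Lower semicontinuity of the Willmore functional for currents, J. Differential Geom. 81 (2009).
\end{thebibliography}
\end{document}
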